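\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{theorem}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ip}{\mathbin{\lrcorner}}
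\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{The Bertram--Ein--Lazarsfeld bound fails in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subseteq\PP^n$ be a smooth variety of codimension $c$, cut out by forms of degrees $d_1\geq d_2\geq\cdots$. In characteristic zero, Bertram, Ein and Lazarsfeld proved that $\reg X\leq d_1+\cdots+d_c-c+1$. We give counterexamples in every positive characteristic. They include a surface in $\PP^5$ in characteristic $2$, and a variety of dimension $18$ in each characteristic. Using generic linkage, we also prove that $\reg X\leq(\dim X)(d_1+\cdots+d_c-c)+1$ whenever the pair $(\PP^n,\cI_X^c)$ is $F$-pure, and we show that for such pairs a factor linear in $\dim X$ is necessary.
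\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field, and let $X\subseteq\PP^n_k$ be a reduced equi-dimensional subscheme of codimension $c\geq1$ and dimension $s\geq1$. Suppose that $X$ is cut out, as a scheme, by nonzero forms $f_1,\dots,f_m$ of degrees $d_1\geq\cdots\geq d_m$, and put
\[\delta=d_1+\cdots+d_c-c.\]
When $m=c$, the Castelnuovo--Mumford regularity $\reg X$ of the ideal sheaf $\cI_X$ equals $\delta+1$. In characteristic zero this is the worst case, provided that the singularities are mild.

\begin{theorem}[\cite{BEL}, \cite{CU}, \cite{dFE}, Corollary 1.2 in \cite{Niu}]
\label{thm:BEL}
Assume that $k$ has characteristic $0$. If $X$ is smooth, or more generally if the pair $(\PP^n,\cI_X^c)$ is log canonical, then $\reg X\leq\delta+1$.
\end{theorem}

The smooth case is the theorem of Bertram, Ein and Lazarsfeld \cite{BEL}. Chardin and Ulrich \cite{CU} used linkage to extend it to local complete intersections with rational singularities, and de Fernex and Ein \cite{dFE} treated log canonical pairs. This bound was a principal reason for studying the singularities of generic links. Niu \cite{Niu} derives it from a vanishing theorem of Kodaira type, together with a local description of the Grauert--Riemenschneider sheaf of a generic link by a multiplier ideal.

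Ma, Page, R.G., Taylor and Zhang \cite{MPRTZ} carried Niu's local description over to characteristic $p$ for ideals with a reduction generated by at most $c+1$ elements. In their work $F$-pure pairs replace log canonical ones, and the present paper asks what becomes of the global statement. Regularity bounds in characteristic $p$ were obtained in \cite{CU} and improved by Chardin \cite{Cha} and Fall \cite{Fall}, but they carry an extra factor that grows with $s$. To our knowledge it has remained open whether any such factor is needed. The failure of Kodaira vanishing \cite{Ray}, \cite{LR} does not decide this, because a counterexample must also have equations of small degree relative to its cohomology. We show that Theorem \ref{thm:BEL} is false in characteristic $p$, already for smooth varieties.

\begin{theorem}[Corollary \ref{cor:aci}, Example \ref{ex:surface}, Theorem \ref{thm:uniform}]
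\label{thm:A}
Assume that $k$ has characteristic $p>0$.
\begin{enumerate}
\item For every $c>p$ there is a smooth variety $X\subseteq\PP^{2c-1}$ of codimension $c$, cut out by $c$ forms of some degree $d$ and one form of smaller degree, with $\reg X>c(d-1)+1=\delta+1$. For $p=2$ there is a smooth surface in $\PP^5$, cut out in degrees $10,10,10,9$, with $\reg X\geq29$.
\item There is a smooth variety $X$ of dimension $18$ with $\reg X>\delta+1$.
\item For every $\lambda<3/2$ there is a smooth variety $X$ with $\reg X>\lambda(\delta+1)$.
\end{enumerate}
\end{theorem}

By (2), the bound is not restored by assuming that $p$ is large compared with the dimension. The same construction shows that the saturation bound of Ein, H\`a and Lazarsfeld \cite{EHL} fails for smooth surfaces in every positive characteristic (Corollary \ref{cor:sat}).

Our second result is the characteristic $p$ replacement for Theorem \ref{thm:BEL}. It is optimal up to an absolute constant.

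\begin{theorem}[Theorems \ref{thm:upper} and \ref{thm:lower}]
\label{thm:B}
Assume that $k$ has characteristic $p>0$.
\begin{enumerate}
\item If $(\PP^n,\cI_X^c)$ is $F$-pure, then $\reg X\leq s\delta+1$.
\item There are strongly $F$-regular varieties $X$ of arbitrarily large dimension $s$ such that $(\PP^n,\cI_X^c)$ is $F$-pure and $\reg X>s\delta/80$.
\end{enumerate}
\end{theorem}

For curves, (1) gives the bound $\delta+1$, so the surface in Theorem \ref{thm:A} has the least possible dimension. The proof of (1) follows the strategy of \cite{CU} and \cite{Cha}: one cuts $X$ by forms of low degree that annihilate cohomology. For smooth $X$, a bound of the same order is due to Chardin \cite{Cha}. The new points in Theorem \ref{thm:B} are the hypothesis and the sharpness.

Our smooth examples come from Frobenius powers on a singular ambient variety. These define nonreduced schemes of large regularity. We perturb their equations so that the scheme becomes smooth. After a finite flat extension the perturbation is only a change of coordinates, so the large regularity survives. The use of inseparable covers follows Raynaud \cite{Ray} and Ekedahl \cite{Eke}, and the use of Frobenius pullbacks of homogeneous bundles follows Lauritzen and Rao \cite{LR}.

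Two questions remain open. For smooth varieties, we do not know whether $\reg X/(\delta+1)$ is bounded. Also, as in Theorem \ref{thm:BEL}, our equations define $X$ as a scheme. We do not know whether the bound can fail when they are required to generate the whole homogeneous ideal of $X$.

Section 2 contains preliminaries, and Section 3 gives the smoothing construction. Section 4 applies it to projective space and Section 5 to the Grassmannian of lines, which proves Theorem \ref{thm:A}. Theorem \ref{thm:B} is proved in Section 6.

\section{$F$-singularities and regularity}

This section fixes notation and records some standard tools. From now on $k$ is algebraically closed of characteristic $p>0$, $F$ is the absolute Frobenius, and $q=p^e$ with $e\geq1$. Varieties are irreducible. We write $R=k[z_0,\dots,z_n]$, and $\m$ denotes the homogeneous maximal ideal of the graded ring at hand.

For a graded module $M$, let $a_i(M)=\sup\{t\mid H^i_\m(M)_t\neq0\}$. If a homogeneous ideal $I\subseteq R$, saturated or not, defines $X$, then $H^i_\m(R/I)_t=H^i(\cI_X(t))$ for $1\leq i\leq n-1$. Hence $\reg X\geq a_i(R/I)+i+1$ for these $i$.

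\begin{remark}
\label{rem:hyper}
Let $\cdots\to L_1\to L_0\to0$ be a complex of graded modules such that $H_j(L)$ has finite length for all $j>0$. Then $H^i_\m(H_j(L))=0$ whenever $i,j>0$. The hypercohomology spectral sequence therefore gives $\HH^i_\m(L)\cong H^i_\m(H_0(L))$ for all $i\geq0$.
\end{remark}

\begin{definition}[{\it cf.} \cite{TW}]
The pair $(\PP^n,\cI_X^c)$ is \textit{$F$-pure} if, for each closed point $x\in X$, we have $\cI_{X,x}^{c(q-1)}\not\subseteq\m_x^{[q]}$ in $\cO_{\PP^n,x}$ for all $q\gg0$.
\end{definition}

Since $\PP^n$ is regular, this is the usual splitting condition. It holds when $X$ is smooth, as one sees from the $(q-1)$-st power of the product of $c$ local coordinates defining $X$.

A variety $Z$ is \textit{$F$-split} if $\cO_Z\to F_*\cO_Z$ splits globally.

\begin{lemma}
\label{lem:split}
Let $Z$ be a smooth $F$-split variety and $\cF$ a coherent sheaf. If $H^i(Z,\omega_Z\otimes\cF)\neq0$, then $H^i(Z,\omega_Z\otimes F^{e*}\cF)\neq0$ for all $e$.
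\end{lemma}
\begin{proof}
Dualizing a splitting shows that $\omega_Z$ is a direct summand of $F^e_*\omega_Z$. Thus $\omega_Z\otimes\cF$ is a direct summand of $F^e_*\omega_Z\otimes\cF=F^e_*(\omega_Z\otimes F^{e*}\cF)$.
\end{proof}

We use the following facts about partial flag varieties, and products of them.

\begin{theorem}[see Chapters 2 and 3 of \cite{BK}]
\label{thm:flag}
A flag variety is $F$-split, and its globally generated line bundles have no higher cohomology. In the embedding by a complete ample linear system it is projectively normal, and its homogeneous coordinate ring is Cohen--Macaulay and defined by quadrics.
\end{theorem}

The next form of Bertini's theorem is valid in all characteristics.

\begin{lemma}
\label{lem:bertini}
Let $Z$ be a smooth projective variety with $\cO_Z(1)$ very ample, and let $\cE$ be a vector bundle with $\cE(-1)$ globally generated. Let $\Sigma$ be a locally closed subvariety of the total space of $\cE$ that is smooth over $Z$. Then a general global section of $\cE$ is transverse to $\Sigma$. In particular, the preimage of $\Sigma$ under this section is smooth.
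\end{lemma}
\begin{proof}
Let $h$ be the codimension of $\Sigma$ and fix a closed point $z\in Z$. The map $H^0(\cE)\to\cE/\m_z^2\cE$ is onto. Meeting $\Sigma$ over $z$ imposes $h$ conditions on a section. Fix its value $v\in\Sigma$ at $z$, and let $N_v$ be the normal space of $\Sigma$ at $v$. The fiber of $\cE$ surjects onto $N_v$, since $\Sigma$ is smooth over $Z$. Hence taking the differential is a surjective affine map from the sections with value $v$ to $\Hom(T_zZ,N_v)$. The nonsurjective maps have codimension at least $\dim Z-h+1$ in the latter space. So the sections that fail to be transverse at $z$ have codimension at least $\dim Z+1$, and the union of these sets over all $z$ is not dense.
\end{proof}

\section{Smoothing Frobenius powers}

Here we construct smooth varieties whose regularity is governed by a Frobenius power.

Fix $1\leq b<r$ and let $V=k^r$. Let $G$ be the Grassmannian of $b$-dimensional quotients of $V$, with tautological sequence
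\[0\to\cS\to V\otimes\cO_G\to\cQ\to0\]
and $\cO_G(1)=\det\cQ$. Its affine cone $\widehat G\subseteq\bigwedge^bV^*$ consists of the decomposable $b$-forms. We write $\ip$ for contraction. For $0\neq y\in\widehat G$, the fiber of $\cS$ is
\[\cS_y=\{x\in V\mid x\ip y=0\}=\{y\ip a\mid a\in\textstyle\bigwedge^{b+1}V\},\]
as one checks for $y=e_1^*\wedge\cdots\wedge e_b^*$. In particular $\cS(1)$ is globally generated. For a vector $v$ given in standard coordinates, $v^{(q)}$ denotes the vector of $q$-th powers of its coordinates.

\begin{definition}
\label{def:construction}
Let $P=k[x,y]$ be the coordinate ring of $V\times\bigwedge^bV^*$, a polynomial ring in $n+1=r+\binom rb$ variables. Let $\fp\subseteq P$ be generated by the prime ideal of $\widehat G$, and set
\[\fa=\fp+(x\ip y),\qquad \fa_q=\fa+(x_1^q,\dots,x_r^q),\qquad M_q=P/\fa_q.\]
Here a vector in a list of generators stands for its coordinates. Fix an integer $\alpha\geq2$, and grade $P$ by $\deg x=\alpha$ and $\deg y=\alpha-1$. Choose vectors of general forms
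\[\xi\in V\otimes R_\alpha,\qquad \eta\in\textstyle\bigwedge^bV^*\otimes R_{\alpha-1},\qquad\theta\in\bigwedge^{b+1}V\otimes R_q.\]
Let $I\subseteq R$ be generated by the image of $\fa$ under $(x,y)\mapsto(\xi,\eta)$, together with the coordinates of
\[\xi^{(q)}-\eta^{(q)}\ip\theta.\]
Thus $I$ is generated by $r$ forms of degree $q\alpha$ and by forms of degree less than $2\alpha$.
\end{definition}

\begin{theorem}
\label{thm:smoothing}
In the situation of Definition \ref{def:construction}:
\begin{enumerate}
\item $a_i(R/I)=a_i(M_q)+\kappa$ for every $i$, where $\kappa=r(\alpha-1)+\binom rb(\alpha-2)$;
\item $X=\Proj R/I$ is a smooth variety of dimension $b(r-b)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $w$ be a vector of $\binom r{b+1}$ new variables of degree $1$, indexed like $\theta$, and put
\[R'=R[w]/(w^{(q)}-\theta).\]
This ring is finite and free over $R$, so it is Cohen--Macaulay of dimension $n+1$. Define a graded homomorphism
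\[\psi:P\to R',\qquad x\mapsto\xi-\eta\ip w,\qquad y\mapsto\eta.\]
The images of the variables generate the ideal $(\xi,\eta)R'$. The $n+1$ general forms in $\xi$ and $\eta$ are a system of parameters of $R$. Therefore $\psi$ makes $R'$ a finite free $P$-module.

We claim that $\psi(\fa_q)R'=IR'$. First, $\psi(x^{(q)})=\xi^{(q)}-\eta^{(q)}\ip\theta$, because contraction has integer coefficients. Second,
\[\psi(x\ip y)=\xi\ip\eta-(\eta\ip w)\ip\eta.\]
The expression $(y\ip w)\ip y$ vanishes for $y\in\widehat G$ and all $w$, so the last term has coordinates in $\psi(\fp)R'$. Both ideals contain $\psi(\fp)R'$, and the claim follows. By flatness,
\begin{equation}
\label{eq:flat}
H^i_\m(R/I)\otimes_RR'\cong H^i_\m(R'/IR')\cong H^i_\m(M_q)\otimes_PR'.
\end{equation}
Let $D$ be the degree of the Hilbert series of $R'$ as a rational function. The largest degree in a homogeneous basis of $R'$ over $R$ is $D+n+1$. Over $P$ it is $D+r\alpha+\binom rb(\alpha-1)$. The difference is $\kappa$, so comparing top degrees in (\ref{eq:flat}) proves (1).

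The radical of $\fa_q$ is $\mathfrak q=\fp+(x)$. The ring $P/\mathfrak q$ is the coordinate ring of $\widehat G$, which is Cohen--Macaulay of dimension $b(r-b)+1\geq2$. The same is then true of $R'/\psi(\mathfrak q)R'$, so its $\Proj$ is connected. This scheme is finite and surjective over $X$. Thus $X$ is connected of dimension $b(r-b)$.

It remains to prove smoothness. Where $y\neq0$, the ideal $\fa$ defines the total space $E$ of the pullback of $\cS$ to $\widehat G\setminus\{0\}$, which is a smooth variety. Let $\Sigma_0\subseteq E\times\bigwedge^{b+1}V$ be the subscheme defined by
\[y^{(q)}\ip a=x^{(q)}.\]
Over $E$, the bundle map $a\mapsto y^{(q)}\ip a$ is the Frobenius pullback of $a\mapsto y\ip a$. Hence it is a surjection onto the subbundle $F^{e*}\cS\subseteq\cO_E^r$. The vector $x^{(q)}$ is a section of this subbundle, since $x$ is a section of $\cS$. So $\Sigma_0$ is an affine bundle over $E$, and in particular it is a smooth variety.

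The variety $\Sigma_0$ is stable under scaling $(x,y,a)$ with weights $(\alpha,\alpha-1,q)$. It therefore defines a locally trivial fibration $\Sigma\to\PP^n$ with fiber $\Sigma_0$, inside the total space of
\[\cO(\alpha)^r\oplus\cO(\alpha-1)^{\binom rb}\oplus\cO(q)^{\binom r{b+1}}.\]
The vector $\eta$ vanishes at no point of $X$, since $\xi$ would vanish there too. Hence $X$ is the scheme-theoretic preimage of $\Sigma$ under the general section $(\xi,\eta,\theta)$. It is smooth by Lemma \ref{lem:bertini}.
\end{proof}

\section{Regularity of smooth almost complete intersections}

In this section we take $b=1$, $r=c\geq2$ and $q=p$ in Definition \ref{def:construction}. Then $n=2c-1$, $(\theta_{ij})$ is an alternating matrix of general forms of degree $p$, and
\[I=\Big(\ \sum_{j=1}^c\xi_j\eta_j,\quad \xi_i^p-\sum_{j=1}^c\theta_{ij}\eta_j^p\ \ (1\leq i\leq c)\ \Big).\]
By Theorem \ref{thm:smoothing}, $I$ defines a smooth variety $X\subseteq\PP^{2c-1}$ of codimension $c$. It has $c$ generators of degree $p\alpha$ and one of degree $2\alpha-1$, so $\delta+1=cp\alpha-c+1$. For $j\geq0$, put $\ell_j=jp/2$ if $j$ is even and $\ell_j=(j-1)p/2+1$ if $j$ is odd.

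\begin{theorem}
\label{thm:aci}
For this variety,
\[\reg X-(\delta+1)\geq(c-p)\alpha-\ell_{c-1}-c+1.\]
\end{theorem}
\begin{proof}
Let $A=P/(x_1^p,\dots,x_c^p)$ and $f=\sum x_iy_i$. Then $M_p=A/(f)$, and $f^p=0$ in $A$. Consider the complex
\[L:\quad\cdots\xrightarrow{\ f^{p-1}}L_3\xrightarrow{\ f\ }L_2\xrightarrow{\ f^{p-1}}L_1\xrightarrow{\ f\ }L_0\to0,\qquad L_j=A(-\ell_j(2\alpha-1)).\]
After inverting $y_i$ we may use $f$ as a variable in place of $x_i$. Then $A_{y_i}=B[f]/(f^p)$ for a subring $B$, and $L_{y_i}$ is exact in positive degrees. The $x_i$ are nilpotent, so $H_j(L)$ has finite length for $j>0$. Since $A$ is Cohen--Macaulay of dimension $c$, Remark \ref{rem:hyper} gives
\[H^1_\m(M_p)\cong H_{c-1}(H^c_\m(L)),\qquad H^c_\m(A)=k[x]/(x_1^p,\dots,x_c^p)\otimes_kH^c_{(y)}(k[y]).\]

Put $\epsilon=0$ if $c-1$ is even and $\epsilon=p-2$ if $c-1$ is odd. In both cases $\epsilon+2\ell_{c-1}=(c-1)p$. Consider the nonzero class
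\[\zeta=\Big[\frac{x_1^\epsilon}{y_1\cdots y_c}\Big]\in H^c_\m(L_{c-1}).\]
It is killed by every $y_i$, hence by $f$, so it is a cycle. The incoming differential is multiplication by $f^{\epsilon+1}$, whose image involves only monomials of degree at least $\epsilon+1$ in $x$. So $\zeta$ is not a boundary. Its degree is
\[\epsilon\alpha-c(\alpha-1)+\ell_{c-1}(2\alpha-1)=((c-1)p-c)\alpha+c-\ell_{c-1}.\]
Here $\kappa=c(2\alpha-3)$, and Theorem \ref{thm:smoothing} yields
\[\reg X\geq a_1(R/I)+2\geq((c-1)p+c)\alpha-\ell_{c-1}-2c+2.\]
Subtracting $cp\alpha-c+1$ gives the statement.
\end{proof}

\begin{corollary}
\label{cor:aci}
We have
\[\liminf_{\alpha\to\infty}\frac{\reg X}{\delta+1}\geq1+\frac1p-\frac1c.\]
In particular, if $c>p$ and $\alpha\gg0$, then $\reg X>\delta+1$.
\end{corollary}
\begin{proof}
Divide the inequality of Theorem \ref{thm:aci} by $\delta+1=cp\alpha-c+1$.
\end{proof}

\begin{example}
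\label{ex:surface}
Let $p=2$, $c=3$ and $\alpha=5$. Take general quintics $\xi_i$, quartics $\eta_i$ and quadrics $\theta_{ij}$ on $\PP^5$. The four forms
\begin{gather*}
\xi_1^2+\theta_{12}\eta_2^2+\theta_{13}\eta_3^2,\qquad
\xi_2^2+\theta_{12}\eta_1^2+\theta_{23}\eta_3^2,\qquad
\xi_3^2+\theta_{13}\eta_1^2+\theta_{23}\eta_2^2,\\
\xi_1\eta_1+\xi_2\eta_2+\xi_3\eta_3
\end{gather*}
cut out a smooth surface $X$. Here $\delta+1=28$, while $\reg X\geq29$ by Theorem \ref{thm:aci}.
\end{example}

Over $\mathbb C$, an ideal $(f_1,\dots,f_m)$ defining a smooth variety in $\PP^n$ agrees with its saturation in all degrees at least $d_1+\cdots+d_{n+1}-n$, where $d_i=0$ for $i>m$ \cite[Theorem A]{EHL}. This fails too.

\begin{corollary}
\label{cor:sat}
For every $p$ there is an ideal $I$ with four generators, defining a smooth surface in $\PP^5$, that differs from its saturation in some degree at least $d_1+d_2+d_3+d_4-5$.
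\end{corollary}
\begin{proof}
Take $c=\alpha=3$. The degrees are $3p,3p,3p,5$, and $\kappa=9$. The monomial $\mu=(x_1x_2x_3)^{p-1}$ is nonzero in $M_p$. It lies in the socle, because $x_i\mu=0$ and $y_i\mu=f\cdot(\mu/x_i)$ in $A$. Thus $a_0(R/I)\geq9(p-1)+9=9p$.
\end{proof}

\section{Counterexamples of bounded dimension}

The counterexamples of Corollary \ref{cor:aci} have dimension at least $p$. To remove this dependence we now take $b=2$, so that $\cQ$ has rank two and $\omega_G=\cO_G(-r)$.

\begin{theorem}
\label{thm:uniform}
In every characteristic $p>0$:
\begin{enumerate}
\item there is a smooth variety $X$ of dimension $18$ with $\reg X>\delta+1$;
\item for each $\lambda<3/2$ there is a smooth variety $X$ with $\reg X>\lambda(\delta+1)$.
\end{enumerate}
\end{theorem}

The proof rests on two nonvanishing statements. The first is in the spirit of \cite{RSV}, where Frobenius pushforwards on this Grassmannian are analyzed through the modular representations of $\SL_2$. We need only one cohomology class, and we construct it directly.

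\begin{lemma}
\label{lem:Q}
Let $b=2$ and let $r\geq3$ be odd. Put $t_q=q(r-1)/2-r$. Then $H^1(G,(F^{e*}\cQ)(t_q))\neq0$ for every $q=p^e$.
\end{lemma}
\begin{proof}
The sheaf in question is $\omega_G\otimes F^{e*}(\cQ(\frac{r-1}2))$, and $G$ is $F$-split. By Lemma \ref{lem:split} we may assume $q=p$.

Let $W$ be a vector space with basis $u,v$. By Euler's relation, the differential of an element of $\Sym^pW$ lies in the kernel $\Sym^{p-2}W\otimes\bigwedge^2W$ of the multiplication $\Sym^{p-1}W\otimes W\to\Sym^pW$. This defines a $\GL(W)$-linear map $\rho$, given up to sign by $u^iv^{p-i}\mapsto i\,u^{i-1}v^{p-i-1}\otimes(u\wedge v)$. It is onto, and its kernel is spanned by $u^p$ and $v^p$. We obtain an exact sequence
\[0\to F^*\cQ\to\Sym^p\cQ\xrightarrow{\ \rho\ }(\Sym^{p-2}\cQ)(1)\to0.\]
It suffices to show that $\rho$ is not surjective on global sections after twisting by $t_p$.

The Grassmannian is the quotient by $\GL(W)$ of the open set of spanning tuples in $W^r$, whose complement has codimension $r-1\geq2$. Hence
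\[H^0(G,(\Sym^j\cQ)(t))=\big(\Sym^jW\otimes k[W^r]_{j+2t}\big)^{\SL(W)}.\]
For both the source and the target of $\rho$, the polynomial degree is $p+2t_p=r(p-2)$.

Let $L=\Sym^{p-2}W$. As an $\SL(W)$-module it is self-dual, because $p-2<p$. Its dimension $p-1$ is a unit in $k$, so the trace splits off the trivial module from $L\otimes L^*$. Since $r$ is odd, $L^*$ is a direct summand of $L^{\otimes r}$. In turn $L^{\otimes r}$ is a direct summand of $k[W^r]_{r(p-2)}$, namely the polynomials of degree $p-2$ in each of the $r$ vectors. So the map on global sections has
\[\Hom_{\SL(W)}(L,\Sym^pW)\to\Hom_{\SL(W)}(L,L)\]
as a direct summand. The identity is not in the image of this map. Indeed, by weights, an equivariant section of $\rho$ would send $u^{p-2}$ to a nonzero multiple of $u^{p-1}v$. But the substitution $u\mapsto u$, $v\mapsto u+v$ fixes the first vector and not the second.
\end{proof}

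\begin{lemma}
\label{lem:M}
Let $b=2$, let $p$ be odd and let $r\geq9$ be odd. For this lemma, give every variable of $P$ degree one. Then $H^2_\m(M_q)$ is nonzero in degree $\tau_q=\frac32q(r-3)-2r+3$.
\end{lemma}
\begin{proof}
The open subset $\{y\neq0\}$ of $\Proj P/\fa$ is the total space $\pi:Z\to G$ of $\cN=\cS(1)$, and $\cO_Z(1)=\pi^*\cO_G(1)$. We have $\det\cN=\cO_G(r-3)$, so $\omega_Z=\cO_Z(3-2r)$. The scheme $Z_q=\Proj M_q$ is defined in $Z$ by the $q$-th Frobenius power of the ideal of the zero section $Z_1$. Thus
\[H^2_\m(M_q)_{\tau_q}=H^1(\cO_{Z_q}(\tau_q))=H^1\Big(Z,\ \omega_Z\otimes F^{e*}\big(\cO_{Z_1}(\tfrac32(r-3))\big)\Big).\]

The variety $Z$ is $F$-split. To see this, note that $Z\setminus Z_1$ is a $\mathbb G_m$-bundle $\Spec\bigoplus_{j\in\mathbb Z}\cL^j$ over a flag variety. A splitting of the flag variety gives maps $F_*\cL^{pj}\to\cL^j$. Together with zero on the other summands, these split $Z\setminus Z_1$. The splitting extends to $Z$, because $Z_1$ has codimension $r-2\geq2$. By Lemma \ref{lem:split} we may now assume $q=p$.

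For a vector bundle $\cE$, let $\bigoplus_jT^j\cE$ be the quotient of $\Sym\cE$ by the ideal generated by $F^*\cE\subseteq\Sym^p\cE$. Then $\pi_*\cO_{Z_p}=\bigoplus_jT^j(\cN^*)$. The top piece has index $h=(r-2)(p-1)$ and equals $(\det\cN)^{1-p}$. Sections of $\cN$ act on this algebra by differentiation, and their $p$-th powers act as zero. The resulting map
\[T^p\cN\otimes T^h(\cN^*)\to T^{h-p}(\cN^*)\]
is an isomorphism, as one sees on local monomial bases. Since $\tau_p+p-(p-1)(r-3)=t_p$, it follows that $(T^p\cS)(t_p)$ is a direct summand of $\pi_*\cO_{Z_p}(\tau_p)$. We must show that it has nonzero $H^1$.

Twist the exact sequences
\[0\to F^*\cS\to\cO_G^r\to F^*\cQ\to0,\qquad 0\to F^*\cS\to\Sym^p\cS\to T^p\cS\to0\]
by $t_p$. The first sequence and Lemma \ref{lem:Q} show that $H^2((F^*\cS)(t_p))\neq0$. By the second, it remains to see that $H^2((\Sym^p\cS)(t_p))=0$. This is the cohomology of $\cO_{\PP(\cN)}(p)\otimes\cO_G(t_p-p)$ on the flag variety $\PP(\cN)$ of rank one quotients of $\cN$. The conditions $p\geq3$ and $r\geq9$ give $t_p\geq p$, and $\cN$ is globally generated. So this line bundle is globally generated, and Theorem \ref{thm:flag} applies.
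\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
For $p=2$ use Corollary \ref{cor:aci}, with $c=19$ for (1) and $c\gg0$ for (2).

Let $p$ be odd. Let $X$ be given by Theorem \ref{thm:smoothing} with $b=2$ and $r\geq9$ odd. It is a smooth variety of dimension $2(r-2)$, and $n$ depends only on $r$. The degrees of its equations give $\delta+1\leq\alpha(rq+2n)$.

The module $H^2_\m(M_q)=H^2_{(y)}(M_q)$ is bigraded by the degrees in $x$ and in $y$, and all its $x$-degrees are nonnegative. By Lemma \ref{lem:M} it has a nonzero element of some bidegree $(i,j)$ with $i+j=\tau_q$. In the grading of Definition \ref{def:construction}, this element has degree $\alpha i+(\alpha-1)j\geq(\alpha-1)\tau_q$. Since $\kappa\geq0$, Theorem \ref{thm:smoothing} gives
\[\frac{\reg X}{\delta+1}\geq\frac{\alpha-1}{\alpha}\cdot\frac{\frac32q(r-3)-2r+3}{rq+2n}.\]
As $q$ and $\alpha$ tend to infinity, the right side tends to $\frac32(1-\frac3r)$. For $r=11$ this limit is $12/11$ and $\dim X=18$, which proves (1). Taking $r$ large proves (2).
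\end{proof}

\section{Regularity of $F$-pure pairs via generic linkage}

We return to the notation $X$, $c$, $s$, $f_i$, $d_i$, $\delta$ of the introduction. Let $I_X$ be the full homogeneous ideal of $X$, and let $A=R/I_X$.

\begin{theorem}
\label{thm:upper}
If $(\PP^n,\cI_X^c)$ is $F$-pure, then $H^i(\cI_X(t))=0$ for $1\leq i\leq s$ and $t\geq(s-i+1)\delta$, provided that $\delta>0$. In all cases $\reg X\leq s\delta+1$.
\end{theorem}

Let $\fc\subseteq R_\delta$ be the set of forms $g$ with the following property: the multiplication map $g:A\to A(\delta)$ factors through a graded $R$-module $B$ such that $H^i_\m(B)_t=0$ for all $i$ and all $t>0$. Taking direct sums of such modules shows that $\fc$ is a vector space. It contains $(I_X)_\delta$. The next lemma is the only place where $F$-purity is used.

\begin{lemma}
\label{lem:annihilators}
If $(\PP^n,\cI_X^c)$ is $F$-pure, then $\fc$ has no base point on $X$.
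\end{lemma}
\begin{proof}
Let $x\in X$ be a closed point, say $x=[1:0:\cdots:0]$. Choose $q$ larger than every $a_i(A)$, and a product $h=\prod f_j^{m_j}$ with $\sum m_j=c(q-1)$ and $h\notin(z_1^q,\dots,z_n^q)$. Each $f_j$ lies in $(z_1,\dots,z_n)$. Hence $m_j\leq q-1$ for all $j$, and $\deg h\leq(q-1)(\delta+c)$. Some monomial $z_0^lz_1^{e_1}\cdots z_n^{e_n}$ with all $e_j<q$ occurs in $h$. It satisfies $\sum e_j\geq c(q-1)$, so $l\leq(q-1)\delta$. Write $l=q\gamma+e_0$ with $0\leq e_0<q$. Then $\gamma\leq\delta$.

For $w\in R$, expand $hw=\sum_\nu w_\nu^q\,\nu$, where $\nu$ runs over the monomials with all exponents less than $q$. Put $\phi(w)=w_\mu$ for $\mu=z_0^{e_0}\cdots z_n^{e_n}$. Then $\phi$ is additive, $\phi(v^qw)=v\phi(w)$, and $\phi(R_{qt})\subseteq R_{t+\gamma}$. The monomial $z_0^\gamma$ occurs in $\phi(1)$, so $\phi(1)$ does not vanish at $x$.

We have $I_X^{c(q-1)+1}\subseteq I_X^{[q]}$. Indeed, by flatness of Frobenius the associated primes of $I_X^{[q]}$ are the minimal primes of $I_X$, and at these primes $I_X$ has $c$ generators. Hence $hI_X\subseteq I_X^{[q]}$, which gives $\phi(I_X)\subseteq I_X$.

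Let $B=\bigoplus_tA_{qt}$, with $A_{qt}$ placed in degree $t$ and $R$ acting through $q$-th powers. Then $H^i_\m(B)_t=H^i_\m(A)_{qt}=0$ for $t>0$. The composition of the $q$-th power map $A\to B$ with $z_0^{\delta-\gamma}\phi:B\to A(\delta)$ is multiplication by $z_0^{\delta-\gamma}\phi(1)$. So this form lies in $\fc$, and it does not vanish at $x$.
\end{proof}

The next two lemmas are standard in linkage theory (compare \cite{CU} and \cite{Niu}). We use indeterminate coefficients to avoid any separability hypothesis.

\begin{lemma}
\label{lem:generic}
For $1\leq j\leq c$ let $h_j=f_j+\sum_{l>c}u_{jl}f_l$, where $u_{jl}$ is a form of degree $d_j-d_l$ with indeterminate coefficients. Let $K$ be the field generated over $k$ by these coefficients. Then $\Gamma=V(h_1,\dots,h_c)\subseteq\PP^n_K$ is a reduced complete intersection containing $X_K$.
\end{lemma}
\begin{proof}
Consider the universal zero scheme of the $h_j$ in the product of $\PP^n\setminus X$ with the space of coefficients. It has no point at which all $f_l$ with $l>c$ vanish. Over the rest of $\PP^n\setminus X$ it is an affine subbundle of codimension $c$. Passing to the generic fiber, $\Gamma\setminus X_K$ is empty or regular of codimension $c$. So $\Gamma$ is a complete intersection.

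At a generic point of $X$, the $f_l$ span the $c$-dimensional conormal space. Thus $f_1,\dots,f_c$ can be made into a basis by adding suitable combinations of the remaining $f_l$, and generic combinations then also give a basis. So $\Gamma$ agrees with $X_K$ at the generic points of $X_K$. Being Cohen--Macaulay and generically reduced, $\Gamma$ is reduced.
\end{proof}

\begin{lemma}
\label{lem:link}
Over any field, let $\Gamma'\subseteq\PP^n$ be a reduced complete intersection of dimension $i\geq1$, whose degrees have sum $\sigma$. Let $X'$ be a union of components of $\Gamma'$, with the reduced structure. Then $H^i(\cI_{X'}(t))=0$ for $t\geq\sigma-n$.
\end{lemma}
\begin{proof}
Let $Y$ be the link of $X'$ in $\Gamma'$, and let $\cJ=\cI_{X'}/\cI_{\Gamma'}$. Since $H^i(\cI_{\Gamma'}(t))=0$, it suffices to treat $H^i(\cJ(t))$. This group is dual to $\Hom(\cJ,\cO_{\Gamma'}(\sigma-n-1-t))$. Now $\cJ$ is the annihilator of the ideal of $Y$ in $\cO_{\Gamma'}$, so $\mathcal Hom(\cJ,\cO_{\Gamma'})=\mathcal End(\cJ)$. This is a coherent sheaf of subrings of the total quotient ring of $Y$. It is therefore the structure sheaf of a reduced scheme, finite over $Y$, all of whose components have positive dimension. On such a scheme a negative power of an ample line bundle has no nonzero section.
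\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
If $c=1$ or $d_2=1$, then $X$ is a linear space, or a hypersurface of degree at most $d_1=\delta+1$ in a linear space, and the statement is clear. Otherwise $\delta\geq d_1$, so $(I_X)_\delta$ has no base point outside $X$. By Lemma \ref{lem:annihilators}, $\fc$ is base point free on $\PP^n$.

Fix $1\leq i\leq s$ and put $l=s-i$. Take $\Gamma$ as in Lemma \ref{lem:generic}. Let $g_1,\dots,g_l$ be linear combinations of a basis of $\fc$ with new indeterminate coefficients. We enlarge $K$ to contain these coefficients and extend all scalars to $K$. This does not affect the vanishing of cohomology, and each $g_j$ still has the factorization property that defines $\fc$.

The generic member of a base point free linear system on a reduced scheme contains no component and is reduced, because the incidence scheme is a vector bundle over the given scheme. Hence $g_1,\dots,g_l$ is a regular sequence on $\cO_X$ and on $\cO_\Gamma$. Moreover $X'=X\cap V(g_1,\dots,g_l)$ and $\Gamma'=\Gamma\cap V(g_1,\dots,g_l)$ are reduced of pure dimension $i$. Lemma \ref{lem:link}, with $\sigma=(l+1)\delta+c$, gives
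\[H^i(\cI_{X'}(t))=0\qquad\text{for }t\geq(l+1)\delta-s.\]

Let $C_j$ be the Koszul complex of $g_1,\dots,g_j$ on $A$. For $0\leq j<l$ there is an exact sequence
\[\HH^i_\m(C_j)_{t-\delta}\xrightarrow{\ g_{j+1}\ }\HH^i_\m(C_j)_t\longrightarrow\HH^i_\m(C_{j+1})_t.\]
Multiplication by $g_{j+1}$ on $A$ factors through a module $B$ with no local cohomology in positive degrees. So the first map factors through the degree $t-\delta$ part of the local hypercohomology of the Koszul complex of $g_1,\dots,g_j$ on $B$. The terms of that complex are sums of modules $B(-a\delta)$ with $0\leq a\leq j$. Hence the first map is zero when $t>(j+1)\delta$. For $t>l\delta$ we obtain injections
\[H^i(\cI_X(t))=\HH^i_\m(C_0)_t\hookrightarrow\cdots\hookrightarrow\HH^i_\m(C_l)_t=H^i(\cI_{X'}(t)),\]
where the last equality is Remark \ref{rem:hyper}. Thus $H^i(\cI_X(t))=0$ for $t\geq(l+1)\delta$, which is the first assertion.

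It remains to check that $H^i(\cI_X(s\delta+1-i))=0$ for all $i\geq1$. For $i\leq s$ this follows from $s\delta+1-i\geq(s-i+1)\delta$. The group $H^{s+1}(\cI_X(t))$ is a quotient of $H^{s+1}(\cI_\Gamma(t))$, which vanishes for $t\geq\delta-s$. For $i>s+1$ we have $H^i(\cI_X(t))=H^i(\cO_{\PP^n}(t))$, which vanishes for $t\geq-n$.
\end{proof}

Finally we show that the factor $s$ has the right order.

\begin{theorem}
\label{thm:lower}
Let $r\geq3$ be odd and $s=4r-10$. In every characteristic $p>0$ there is a strongly $F$-regular variety $X\subseteq\PP^n$ of dimension $s$ such that $(\PP^n,\cI_X^c)$ is $F$-pure and $\reg X>s\delta/80$.
\end{theorem}
\begin{proof}
Let $G$ be the Grassmannian of Lemma \ref{lem:Q}. Embed $Z=G\times G$ in $\PP^n$ by the complete linear system of $\cO_G(1)\boxtimes\cO_G(1)$. Note that $n$ does not depend on $q$. The rank four bundle $\cG=F^{e*}\cQ\boxtimes F^{e*}\cQ$ is globally generated, with $\cG^*\cong\cG(-q)$ and $\det\cG=\cO_Z(2q)$. By Lemma \ref{lem:Q} and the K\"unneth formula, $H^2(Z,\cG(t_q))\neq0$.

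Let $\varphi:\cO_Z^5\to\cG(1)$ be general, and let $X\subseteq Z$ be defined by the maximal minors of $\varphi$. As a set, $X$ is the image of the intersection of five general very ample divisors in the bundle $\PP(\cG(1))$ of rank one quotients. So $X$ is nonempty and irreducible.

By Lemma \ref{lem:bertini}, $\varphi$ is transverse to every rank stratum. Let $x\in X$ be a closed point where $\varphi$ has rank $4-j$. Near $x$, the map $\varphi$ is the direct sum of an isomorphism and a $j\times(j+1)$ matrix $\Psi$ that vanishes at $x$. Transversality says that the entries of $\Psi$ are part of a regular system of parameters of $\cO_{Z,x}$. Thus $X$ has codimension two in $Z$ and dimension $s$. Its singularities are those of generic determinantal rings, so it is strongly $F$-regular \cite[Section 7]{HH}.

Lift $\Psi$ to $\cO_{\PP^n,x}$, and let $v_1,\dots,v_{c-2}$ be parameters defining $Z$. Let $\Delta$ and $\Delta'$ be the minors of $\Psi$ that omit the last and the first column. Their main diagonals are disjoint. So $v_1\cdots v_{c-2}\Delta\Delta'\in\cI_{X,x}^c$ is a polynomial in regular parameters whose initial term, for a diagonal term order, is squarefree (compare \cite[Section 4]{PT}). Its $(q'-1)$-st power lies outside $\m_x^{[q']}$ for every power $q'$ of $p$. Hence $(\PP^n,\cI_X^c)$ is $F$-pure.

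By Theorem \ref{thm:flag}, $X$ is cut out in $\PP^n$ by quadrics and five forms of degree $2q+4$. Thus $\delta\leq10q+15+n$. The Hilbert--Burch resolution of $X$ in $Z$ is
\[0\to\cG(-3q-5)\to\cO_Z(-2q-4)^5\to\cI_X/\cI_Z\to0.\]
Since $Z$ is arithmetically Cohen--Macaulay of dimension at least $4$, all twists of $\cO_Z$ and of $\cI_Z$ have vanishing $H^2$. For $t=t_q+3q+5$ we therefore have surjections
\[H^1(\cI_X(t))\twoheadrightarrow H^1((\cI_X/\cI_Z)(t))\twoheadrightarrow H^2(\cG(t_q))\neq0.\]
So $\reg X>q(r+5)/2-r$, and
\[\liminf_{q\to\infty}\frac{\reg X}{\delta}\geq\frac{r+5}{20}=\frac{s+30}{80}.\]
Any sufficiently large $q$ gives the required variety.
\end{proof}

\end{document}
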